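\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\stz}{\mathrm{Stz}}

\begin{document}

\title{Asymptotic stability and energy threshold for discrete breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Klein--Gordon lattices on $\Z^d$ with a general smooth on-site potential.
For $d\ge3$ we prove that the one-site breathers of MacKay and Aubry are asymptotically stable in the energy space, under explicit conditions on the uncoupled oscillator.
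The earlier theorem of Bambusi concerns chains whose anharmonicity vanishes to eighth order.
For $d\ge2$ we prove that the energy of nonresonant breathers is bounded away from zero, as conjectured by Flach, Kladko and MacKay.
Both results rest on dispersive and Strichartz estimates for the linear lattice.
\end{abstract}

\section{Introduction}

Discrete breathers are motions of a translation invariant nonlinear lattice which are periodic in time and localized in space \cite{ST88,MA94}.
They offer a mechanism by which a perfect crystal can store energy at one place, and they have been observed in Josephson ladders \cite{TMO00} and in micromechanical arrays \cite{SHS06} (see \cite{FG08} for a survey).

We work with the Klein--Gordon lattice
\begin{equation}\label{KG}
\ddot q_n+V'(q_n)=\e(\Delta q)_n,\qquad (\Delta q)_n=\sum_{|m-n|=1}(q_m-q_n),\qquad n\in\Z^d,
\end{equation}
where $\e>0$ and $V\in C^\infty(\R;\R)$ satisfies $V(0)=V'(0)=0$, $V''(0)=1$.
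We put $\beta=V'''(0)$.
The state $u=(q,\dot q)$ belongs to the energy space $\mathcal H=l^2(\Z^d;\R^2)$.
On this space \eqref{KG} is an ordinary differential equation with the conserved energy
\[
E=\sum_n\Big(\frac12\dot q_n^2+V(q_n)+\frac\e2\sum_{j=1}^d(q_{n+e_j}-q_n)^2\Big).
\]
Let $U_0(t)$ be the flow of $\ddot q+q=\e\Delta q$.
Its frequencies fill the phonon band $[1,\sqrt{1+4d\e}]$.

\begin{definition}
A \emph{breather} is a nonzero time-periodic solution in $\mathcal H$.
It is \emph{nonresonant} if it has a period $T$ such that no integer multiple of $2\pi/T$ lies in the phonon band.
A solution \emph{scatters} if $\|u(t)-U_0(t)u_+\|_{\mathcal H}\to0$ as $t\to\infty$ for some $u_+\in\mathcal H$.
\end{definition}

The basic examples of breathers come from the uncoupled lattice.
Fix a nonconstant periodic solution of $\ddot x+V'(x)=0$, with fundamental frequency $\omega_0$ and time average $\bar x$.
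For $d\ge3$ let $P_d$ be the probability that the simple random walk on $\Z^d$ returns to its starting point; for instance $1/P_3=2.936\ldots$.
We use the following conditions.
\begin{itemize}
\item[(A1)] At the chosen orbit, the frequency of the oscillator has nonzero derivative with respect to its energy.
\item[(A2)] $1/\omega_0\notin\Z$. If $\beta\ne0$, also $2/\omega_0\notin\Z$.
\item[(A3)] The number $\gamma:=\beta\bar x$ satisfies $|\gamma|<1/P_d$.
\end{itemize}
Under (A1) and $1/\omega_0\notin\Z$, MacKay and Aubry \cite{MA94} showed that the motion in which the site $0$ oscillates and all other sites rest persists for small $\e$.
This gives a family of breathers
\[
u(t)=\Phi(\omega,\omega t),\qquad \omega\text{ near }\omega_0,
\]
with $\Phi(\omega,\cdot)$ defined on $\T=\R/2\pi\Z$.
We recall the construction in Lemma \ref{lem:br}.

\begin{example}[$\phi^4$ and sine-Gordon lattices]
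For $V=q^2/2+q^4/4$, every nonconstant orbit satisfies (A1)--(A3).
For $V=1-\cos q$, every nonconstant periodic orbit with $1/\omega_0\notin\Z$ does.
\end{example}

\begin{example}[Morse lattice]
For $V=(1-e^{-q})^2/2$ we have $\beta=-3$, and the periodic orbits are $e^{x(t)}=\omega_0^{-2}(1+\sqrt{1-\omega_0^2}\cos\omega_0t)$.
Hence $\bar x=\log\frac{1+\omega_0}{2\omega_0^2}$.
For $d=3$, the conditions hold whenever $0.54\le\omega_0<1$ and $\omega_0\ne2/3$.
\end{example}

One-site breathers are linearly stable under suitable nonresonance conditions \cite{MS98}, and they are stable over exponentially long times \cite{B96}.
Stability for all times is harder, because a breather is not a relative equilibrium and there is no second conserved quantity to control it.
To our knowledge the only result is that of Bambusi \cite{B13}, who proved asymptotic stability for $d=1$ and $V=q^2/2+O(q^8)$.
He names this order of vanishing as the main limitation of his theorem, and it excludes all the examples above.
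For relative equilibria of discrete Schr\"odinger equations see \cite{CT09,KPS09}.

Our starting point is the work of Maeda, Sasaki, Segawa, Suzuki and Suzuki \cite{MSSSS} on nonlinear quantum walks.
They treat the inflection points of a lattice dispersion relation by van der Corput's lemma, refine the bound near the wave fronts following Mielke and Patz \cite{MP10}, and deduce scattering of small states from Strichartz estimates.
We apply this scheme near a breather.
The cube of the refined bound is integrable in time, and for $d\ge3$ this yields both the Strichartz estimate and the local decay estimate that we need.

Our first result requires no flatness of the potential.

\begin{theorem}[Asymptotic stability]\label{thm:stab}
Let $d\ge3$ and assume {\rm (A1)--(A3)}.
For every sufficiently small $\e>0$ there exist $\delta,C_\e>0$ with the following property.
If
\[
\delta_0:=\min_{\theta\in\T}\|u(0)-\Phi(\omega_0,\theta)\|_{\mathcal H}<\delta,
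\]
then $u(t)$ exists for all $t\ge0$ and stays within distance $C_\e\delta_0$ of the orbit $\Phi(\omega_0,\T)$.
Moreover, there exist $\omega_+\in\R$, $u_+\in\mathcal H$ and a $C^1$ function $\theta(t)$ such that $|\omega_+-\omega_0|+\|u_+\|_{\mathcal H}\le C_\e\delta_0$ and
\[
\dot\theta(t)\to\omega_+,\qquad \|u(t)-\Phi(\omega_+,\theta(t))-U_0(t)u_+\|_{\mathcal H}\to0\qquad(t\to\infty).
\]
\end{theorem}

By reversibility, the same holds for negative times.
Condition (A3) keeps the leading part of the linearized operator free of internal modes, see Remark \ref{rem:A3}.
We make no claim when it fails, or for $d\le2$.

The second problem is how much energy is needed to create a breather.
In a chain, breathers can have arbitrarily small energy \cite{BPP10}.
Flach, Kladko and MacKay \cite{FKM97} conjectured, on the basis of scaling arguments and numerics, that for $d\ge2$ the energy of breathers has a positive lower bound; see also \cite{K04}.
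Weinstein \cite{W99} proved this for ground states of the discrete nonlinear Schr\"odinger equation, and noted that his method does not directly apply to Klein--Gordon lattices.
Strichartz estimates exclude small breathers for high powers \cite{SK05}.
In particular, Cuenin and Ikromov \cite{CI21} treat the force $|q|^{2s}q$ with $s\ge4/3$, $s\ge6/7$ and $s>2/3$ for $d=2,3,4$ respectively.
This contains the quartic potential for $d=3,4$.
It leaves open the quartic potential for $d=2$, and every potential with $\beta\ne0$ in these dimensions.

\begin{theorem}[Energy threshold]\label{thm:thr}
Let $\e>0$ be arbitrary and assume $V\ge0$.
\begin{enumerate}
\item For $d\ge3$ there exists $E_*>0$ such that every solution with $E<E_*$ scatters. Hence every breather has $E\ge E_*$.
\item For $d=2$ there exists $c>0$ such that every breather of period $T$ has $E\ge c/(1+T)$.
\end{enumerate}
In particular, for every $d\ge2$ the energies of all nonresonant breathers are bounded below by a positive constant.
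\end{theorem}

The last assertion is the conjecture for \eqref{KG}.
It follows from the first two, because nonresonance forces $2\pi/T$ to exceed the width of the band.
The second assertion also covers breathers with harmonics inside the band.
We do not know whether, for those, the bound is uniform as $T\to\infty$.

Several tools are borrowed.
The modulation method is that of \cite{SW90}, the local decay estimate is of Kato's type \cite{Kato66}, and the quadratic term is removed as in \cite{Sh85}.
From \cite{B13} we take the idea of deleting the central site and absorbing the remaining linear terms by local decay.

Section 2 contains the linear estimates, and Section 3 the treatment of the quadratic term.
Theorems \ref{thm:stab} and \ref{thm:thr} are proved in Sections 4 and 5.

\section{Dispersive and Strichartz estimates}

Constants denoted by $C$ are independent of $\e$, while $C_\e$ may depend on it.
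The symbol of $-\Delta$ is $\sigma(k)=2\sum_j(1-\cos k_j)$.
We set
\[
\Lambda=(1-\e\Delta)^{1/2},\qquad \lambda(k)=(1+\e\sigma(k))^{1/2}.
\]
In the variable $z=\Lambda q+i\dot q$, the flow $U_0(t)$ becomes $e^{-it\Lambda}$.
The weighted spaces $l^2_\pm$ have the norms $\|f\|_\pm=\|\langle n\rangle^{\pm d}f\|_{l^2}$, so that $l^2_+\subset l^1$ and $l^\infty\subset l^2_-$.
The kernels of $\Lambda^{\pm1}$ decrease rapidly, so these operators are bounded on $l^p$ and $l^2_\pm$.

We use van der Corput's lemma in the following form \cite[Ch.~VIII]{Stein}.
If $|\varphi^{(j)}|\ge D$ on an interval, and either $j\ge2$ or $\varphi'$ is monotone, then the integral of $e^{i\varphi}\psi$ over that interval is at most $C_jD^{-1/j}(\|\psi\|_\infty+\|\psi'\|_1)$ in modulus.

The kernel $K_\tau(n)$ of $e^{i\tau\Delta}$ has modulus $\prod_j|J_{n_j}(2\tau)|$, where $J_m$ is the Bessel function.
The classical bound \eqref{bessel} below is the counterpart of the refined estimate in \cite{MP10,MSSSS}.

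\begin{lemma}\label{lem:bessel}
For $y>0$ and $m\in\Z$,
\begin{equation}\label{bessel}
|J_m(y)|\le Cy^{-1/4}\big|y-|m|\big|^{-1/4}.
\end{equation}
Consequently, for $d\ge3$ and $a>0$,
\begin{equation}\label{tail}
\sup_n\int_{|\tau|\ge a}|K_\tau(n)|\,d\tau\le Ca^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $m\ge0$.
Write $2\pi J_m(y)=\int_{-\pi}^\pi e^{i\varphi}dk$ with $\varphi=y\sin k-mk$, and let $D=|y-m|$.
Since $|\varphi''|+|\varphi'''|\ge y$ and $|J_m|\le1$, we have $|J_m(y)|\le Cy^{-1/3}$.
This proves \eqref{bessel} for $D\le y^{1/3}$.

Let $D>y^{1/3}$.
The set where $|\varphi'|\ge D/2$ consists of boundedly many intervals on which $\varphi'$ is monotone.
It contributes at most $C/D\le C(yD)^{-1/4}$.
The complement is empty unless $m<y$.
On it $y|\cos k|\le y-D/2$, so $|\varphi''|^2\ge yD/2$ and the contribution is again at most $C(yD)^{-1/4}$.

The integral $\int_1^\infty y^{-3/4}|y-c|^{-3/4}dy$ is bounded uniformly in $c\ge0$.
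By scaling, $\int_a^\infty|J_m|^3dy\le Ca^{-1/2}$.
H\"older's inequality for three of the Bessel factors, and the bound $1$ for the others, give \eqref{tail}.
\end{proof}

\begin{theorem}[Dispersive estimate]\label{thm:disp}
For $d\ge3$ we have $\|e^{-it\Lambda}f\|_{l^\infty}\le C_\e\langle t\rangle^{-1}\|f\|_{l^1}$.
\end{theorem}

\begin{remark}
This rate is not optimal; for sharp rates see \cite{CI21,BCH24,YZ26}.
It is all we need, and it has a short proof for every $\e$.
\end{remark}

\begin{proof}
It suffices to take $t\ge1$.
Choose $\psi\in C_c^\infty((-1/\e,\infty))$ equal to $1$ on $[0,4d]$.
By Fourier inversion,
\[
e^{-it\Lambda}=\int_\R g_t(\tau)e^{i\tau\Delta}\,d\tau,\qquad
g_t(\tau)=\frac1{2\pi}\int e^{i(\tau\mu-t\sqrt{1+\e\mu})}\psi(\mu)\,d\mu .
\]
The second derivative of the phase has size $t$, so $|g_t|\le C_\e t^{-1/2}$.
For $|\tau|\le c_\e t$ with $c_\e$ small, the first derivative has size $t$, and two integrations by parts give $|g_t(\tau)|\le C_\e t^{-2}$.
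By \eqref{tail}, the kernel of $e^{-it\Lambda}$ is bounded by $C_\e(t^{-2}\,t+t^{-1/2}\,t^{-1/2})$.
\end{proof}

We next consider the lattice with the origin deleted.
Let $\chi$ be the indicator function of $\{|n|=1\}$.
On $l^2(\Z^d\setminus\{0\})$ define
\[
H=-\Delta_D+\gamma\chi,
\]
where $\Delta_Dv$ is obtained by extending $v$ by $v_0=0$, applying $\Delta$, and restricting to $n\ne0$.

\begin{lemma}\label{lem:res}
Let $d\ge3$, and let $\mathsf H$ be either $-\Delta$ or $H$ with $|\gamma|<1/P_d$. Then
\[
\|(\mathsf H-\zeta)^{-1}f\|_-\le C(1+|\zeta|)^{-1}\|f\|_+,\qquad\zeta\in\C\setminus\R.
\]
\end{lemma}

\begin{proof}
The operator $\mathsf H$ is bounded and real, so we may assume that $\zeta$ is bounded and $\operatorname{Im}\zeta>0$.
The kernel of $(-\Delta-\zeta)^{-1}$ is
\[
G_\zeta(n)=i\int_0^\infty e^{i\tau\zeta}K_\tau(n)\,d\tau .
\]
By \eqref{tail} it is uniformly bounded, and for each $n$ it is continuous in $\operatorname{Im}\zeta\ge0$.
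This settles the case $\mathsf H=-\Delta$.

Let $v=(H-\zeta)^{-1}f$, and extend $v$ and $f$ by zero.
Then $v=G_\zeta*(f+h)$, where $h$ is supported in $\{|n|\le1\}$ and
\begin{equation}\label{bs}
v_0=0,\qquad h_n=-\gamma v_n\quad(|n|=1).
\end{equation}
This is a system of $2d+1$ linear equations for $h$.
Its coefficients are continuous in $\operatorname{Im}\zeta\ge0$, and its right hand side is $O(\|f\|_{l^1})$.
By compactness, it suffices to show that for $\operatorname{Im}\zeta\ge0$, the relations \eqref{bs} with $v=G_\zeta*h$ force $h=0$.
They imply that
\begin{equation}\label{real}
\sum_n\bar h_n(G_\zeta*h)_n=-\gamma\sum_{|n|=1}|v_n|^2\in\R .
\end{equation}
Since $h=(-\Delta-\zeta)v$, it is also enough to show $v=0$.

If $\operatorname{Im}\zeta>0$, the left side of \eqref{real} has imaginary part $\operatorname{Im}\zeta\,\|v\|_{l^2}^2$, so $v=0$.

Let $0<\zeta<4d$.
We use a simple case of the Rellich argument of \cite{IM14}.
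By \eqref{real},
\[
\lim_{\nu\downarrow0}\int_{\T^d}\frac{\nu|\hat h(k)|^2}{(\sigma(k)-\zeta)^2+\nu^2}\,dk=0 .
\]
Hence $\hat h$ vanishes at every point where $\sigma=\zeta$ and $\nabla\sigma\ne0$.
Write $\hat h=a_0+\sum_j(a_j\cos k_j+b_j\sin k_j)$.
The set $\{c\in(-1,1)^d:\sum_jc_j=d-\zeta/2\}$ is a nonempty open part of a hyperplane, and $\hat h(k)=0$ whenever $(\cos k_j)_j$ belongs to it.
Changing the sign of $k_j$ gives $b_j=0$.
The affine function $a_0+\sum_ja_jc_j$ then vanishes on the hyperplane, so $\hat h$ is a multiple of $\sigma-\zeta$.
Thus $v$ is supported at the origin, and $v=0$ by \eqref{bs}.

Let $\zeta\le0$.
Then $(\sigma-\zeta)^{-1}$ is integrable, so $v$ and $G_0$ tend to zero at infinity.
The function $G_0$ is a multiple of the Green function of the simple random walk.
Therefore it is positive, harmonic off the origin, and $G_0(e_1)=P_d\,G_0(0)$.
Put $M=\max_{|n|=1}|v_n|/G_0(e_1)$.
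Since $|v|$ is subharmonic in $\{|n|>1\}$, the maximum principle gives $|v_n|\le MG_0(n)$ for $n\ne0$.
At a site $|n|=1$ where the maximum is attained, the equation reads $(2d-\zeta+\gamma)v_n=\sum_{|m-n|=1,\,m\ne0}v_m$.
It follows that
\[
(2d+\gamma)MG_0(e_1)\le M\big(2d\,G_0(e_1)-G_0(0)\big),
\]
that is, $M(1+\gamma P_d)\le0$.
So $M=0$ and $v=0$.

Finally, multiplying $v$ by $(-1)^{n_1+\dots+n_d}$ replaces $(\zeta,\gamma)$ by $(4d-\zeta,-\gamma)$.
This reduces the case $\zeta\ge4d$ to the previous one.
\end{proof}

\begin{remark}\label{rem:A3}
For $\gamma=-1/P_d$, the restriction of $G_0$ is a decaying solution of $Hv=0$.
Thus (A3) stops exactly where a bound state is about to leave the band.
\end{remark}

In the next lemma the dependence on $\e$ matters.
All time norms are taken over an interval $[0,t_1)$ with $t_1\le\infty$, and constants do not depend on $t_1$.

\begin{lemma}[Local decay]\label{lem:loc}
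Let $\mathsf H$ be as in Lemma \ref{lem:res}, with $1+\e\mathsf H\ge1/2$.
If
\[
\dot r=s+F_1,\qquad\dot s=-(1+\e\mathsf H)r+F_2,\qquad r(0)=s(0)=0,
\]
then $\|(r,s)\|_{L^2l^2_-}\le C(1+\e^{-1})\|(F_1,F_2)\|_{L^2l^2_+}$.
\end{lemma}

\begin{proof}
We may assume that $t_1$ is finite and extend $F$ by zero, so that $(r,s)$ is bounded in $l^2$ on $[0,\infty)$.
For $\operatorname{Im}\tau>0$ let $\hat r(\tau)=\int_0^\infty e^{i\tau t}r(t)\,dt$, and define $\hat s,\hat F$ likewise.
Then
\[
(1+\e\mathsf H-\tau^2)\hat r=\hat F_2-i\tau\hat F_1,\qquad\hat s=-i\tau\hat r-\hat F_1 .
\]
For $\operatorname{Re}\tau\ne0$, Lemma \ref{lem:res} with $\zeta=(\tau^2-1)/\e$ gives
\[
\|(1+\e\mathsf H-\tau^2)^{-1}\|_{l^2_+\to l^2_-}\le\frac C{\e+|\tau^2-1|}\le\frac{C(1+\e^{-1})}{(1+|\tau|)^2}.
\]
Apply Plancherel's theorem on the line $\operatorname{Im}\tau=\nu$ and let $\nu\downarrow0$.
\end{proof}

We define
\[
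\stz=L^\infty l^2\cap L^4l^4\cap L^2l^2_-,\qquad\stz^*=L^{4/3}l^{4/3}+L^2l^2_+ .
\]

\begin{lemma}[Strichartz estimate]\label{lem:stz}
Let $d\ge3$ and $(\partial_t+i\Lambda)w=f\in\stz^*$. Then
\[
\|w\|_{\stz}\le C_\e(\|w(0)\|_{l^2}+\|f\|_{\stz^*}).
\]
If $t_1=\infty$, then $e^{it\Lambda}w(t)$ converges in $l^2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal Df(t)=\int_0^te^{-i(t-t')\Lambda}f(t')\,dt'$.
Theorem \ref{thm:disp} and interpolation give $\|e^{-it\Lambda}\|_{l^{4/3}\to l^4}\le C_\e|t|^{-1/2}$.
By the Hardy--Littlewood--Sobolev inequality, $\mathcal D$ maps $L^{4/3}l^{4/3}$ to $L^4l^4$.
By Lemma \ref{lem:loc} with $\mathsf H=-\Delta$ and $w=\Lambda r+is$, it maps $L^2l^2_+$ to $L^2l^2_-$.
For any interval $I$,
\[
\Big\|\int_Ie^{it\Lambda}f\,dt\Big\|_{l^2}^2=2\operatorname{Re}\int_I\langle\mathcal D(1_If),f\rangle\,dt .
\]
Applying this to each of the two summands of $\stz^*$, we obtain $\|\int_Ie^{it\Lambda}f\,dt\|_{l^2}\le C_\e\|1_If\|_{\stz^*}$.
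This gives the $L^\infty l^2$ bound and the convergence.
By duality it also gives $\|e^{-it\Lambda}w(0)\|_{\stz}\le C_\e\|w(0)\|_{l^2}$.

Consequently $f\mapsto\int_0^{t_1}e^{-i(t-t')\Lambda}f(t')\,dt'$ maps $\stz^*$ to $\stz$.
The lemma of Christ and Kiselev \cite{CK01} states that if an integral operator is bounded from $L^p$ to $L^q$ with $p<q$, for Banach space valued functions, then so is its restriction to $t'<t$.
Hence $\mathcal D$ maps $L^{4/3}l^{4/3}$ to $L^2l^2_-$, and $L^2l^2_+$ to $L^4l^4$.
\end{proof}

For $d=2$ the decay is only $t^{-3/4}$ \cite{BG17,CI21}, which is too slow for this argument.
However, the slow decay comes from moving wave packets.
Near the frequencies with zero group velocity the decay is $t^{-1}$, and this gives an inequality which is uniform in the spectral parameter.

\begin{lemma}\label{lem:gn}
Let $d=2$. For all $\mu\in\R$, $\nu>0$ and $v\in l^2$,
\[
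\|v\|_{l^4}\le C_\e\nu^{1/4}\|v\|_{l^2}+C_\e\nu^{-1/2}\|(\Lambda-\mu)v\|_{l^{4/3}}.
\]
\end{lemma}

\begin{proof}
We first claim that, for any $\mu$ and $\nu$, the spectral projection $Q$ of $\Lambda$ onto $[\mu-\nu,\mu+\nu]$ satisfies
\begin{equation}\label{cluster}
\|Q\|_{l^2\to l^4}=\|Q\|_{l^{4/3}\to l^2}\le C_\e\nu^{1/4}.
\end{equation}
Since $\sigma$ is a bi-Lipschitz function of $\lambda$, we may replace $\Lambda$ by $-\Delta$.
Take $\varphi\in C_c^\infty(\R)$ with $\varphi\ge1_{[-1,1]}$, and set $\Pi=\varphi((-\Delta-\mu)/\nu)$.
Because $\|Qf\|_{l^2}^2\le\langle\Pi f,f\rangle$, it suffices to prove $\|\Pi\|_{l^{4/3}\to l^4}\le C\nu^{1/2}$.

Let $A$ be the Fourier multiplier with symbol $a(k_1)a(k_2)$, where $a$ is smooth, equals $1$ near $0$ and $\pi$, and vanishes near $\pm\pi/2$.
By van der Corput's lemma in each variable, the kernel of $e^{it\Delta}A$ is $O(|t|^{-1})$.
Hence $\|e^{it\Delta}A\|_{l^{4/3}\to l^4}\le C|t|^{-1/2}$, and Fourier inversion for $\varphi$ gives
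\[
\|\Pi A\|_{l^{4/3}\to l^4}\le C\int\nu|\hat\varphi(\nu t)|\,|t|^{-1/2}dt\le C\nu^{1/2}.
\]
On the support of the symbol of $1-A$ we have $\nabla\sigma\ne0$.
So the symbol of $\Pi(1-A)$ is bounded and supported in a set of measure $O(\nu)$.
This operator therefore has norm $O(\nu)$ from $l^1$ to $l^\infty$ and norm $O(1)$ on $l^2$.
Interpolation completes the proof of \eqref{cluster}.

Now let $Q_j$, $j\ge0$, project onto $2^j\nu<|\Lambda-\mu|\le2^{j+1}\nu$, and put $f=(\Lambda-\mu)v$.
Using \eqref{cluster} twice,
\[
\|Q_jv\|_{l^4}\le C_\e(2^j\nu)^{1/4-1}\|Q_jf\|_{l^2}\le C_\e(2^j\nu)^{-1/2}\|f\|_{l^{4/3}} .
\]
Summing over $j$ and applying \eqref{cluster} to $Qv$ proves the lemma.
\end{proof}

\section{Normal form}

Put $N(q)=V'(q)-q=\frac\beta2q^2+O(q^3)$.
Both theorems lead to an equation of the form
\begin{equation}\label{zeq}
(\partial_t+i\Lambda)z=-iN(r)+g,\qquad r=\Lambda^{-1}\operatorname{Re}z,
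\end{equation}
where $g$ is either zero or localized in space.
Lemma \ref{lem:stz} controls cubic terms but not quadratic ones.
We remove the latter using the absence of three-phonon resonances, a fact known from kinetic theory \cite{Sp06}.

\begin{lemma}\label{lem:nf}
Let $d\ge1$.
There is a symmetric real-bilinear map $B$ with
\begin{equation}\label{Bbound}
|B(z,z')_n|\le\sum_{m,m'}\kappa(m,m')\,|z_{n-m}|\,|z'_{n-m'}|,
\end{equation}
where $\kappa$ is rapidly decreasing, such that every solution of \eqref{zeq} satisfies
\begin{equation}\label{nf}
-iN(r)+(\partial_t+i\Lambda)B(z,z)=R+2B(g,z).
\end{equation}
If $\|z\|_{l^2}\le1$, then $|R|$ is bounded pointwise by a sum of products of three translates of $|z|$, with summable coefficients that do not depend on $z$.
\end{lemma}

\begin{proof}
We can write $\lambda(k)$ as the Euclidean length of $(1,p(k))$, where $p_j(k)=2\sqrt\e\,|\sin(k_j/2)|$.
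Since $p_j(k+l)\le p_j(k)+p_j(l)$,
\[
\lambda(k+l)\le|(1,p(k)+p(l))|<|(2,p(k)+p(l))|\le\lambda(k)+\lambda(l).
\]
As $\lambda$ is even and positive, it follows that
\[
D_{ab}(k,l)=\lambda(k+l)-a\lambda(k)-b\lambda(l)\ne0\qquad\text{for all }a,b\in\{+,-\}.
\]
Let $B_{ab}$ be the bilinear Fourier multiplier with symbol $\beta/(8\lambda(k)\lambda(l)D_{ab}(k,l))$.
This symbol is smooth on $\T^{2d}$, so its kernel decreases rapidly.
With $z^+=z$ and $z^-=\bar z$, the map $B(z,z')=\sum_{a,b}B_{ab}(z^a,z'^{\,b})$ is symmetric and satisfies \eqref{Bbound}.

Let $f$ be the right side of \eqref{zeq}, so that $\partial_tz^a=-ia\Lambda z^a+f^a$.
Then
\[
(\partial_t+i\Lambda)B(z,z)=\frac{i\beta}8\big(\Lambda^{-1}(z+\bar z)\big)^2+2B(f,z)=\frac{i\beta}2r^2+2B(f,z).
\]
This is \eqref{nf} with $R=-i(N(r)-\frac\beta2r^2)+2B(-iN(r),z)$.
The bound on $R$ follows from \eqref{Bbound} and the decay of the kernel of $\Lambda^{-1}$.
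\end{proof}

\begin{lemma}\label{lem:free}
Let $d\ge3$, and let $z$ solve \eqref{zeq} with $\|z\|_{\stz}\le1$ and $g\in L^2l^2_+$.
Define $z^f$ by $(\partial_t+i\Lambda)z^f=-iN(r)$ and $z^f(0)=z(0)$.
Then
\[
\|z^f\|_{\stz}\le C_\e\big(\|z(0)\|_{l^2}+\|z\|_{\stz}^2+\|z\|_{\stz}\|g\|_{L^2l^2_+}\big).
\]
If $t_1=\infty$, then $\|z(t)\|_{l^4}\to0$ and $e^{it\Lambda}z(t)$ converges in $l^2$.
\end{lemma}

\begin{proof}
A translation by $m$ changes the norms $\|\cdot\|_\pm$ by a factor of at most $C\langle m\rangle^d$.
So Lemma \ref{lem:nf} and H\"older's inequality give
\begin{gather*}
\|B(z,z)\|_{\stz}\le C_\e\|z\|_{\stz}^2,\qquad\|R\|_{L^{4/3}l^{4/3}}\le C_\e\|z\|_{L^4l^4}^3,\\
\|B(g,z)\|_{L^2l^2_+}\le C_\e\|z\|_{L^\infty l^2}\|g\|_{L^2l^2_+}.
\end{gather*}
By \eqref{nf}, $(\partial_t+i\Lambda)(z^f+B(z,z))=R+2B(g,z)$.
The estimate now follows from Lemma \ref{lem:stz}.

Let $t_1=\infty$.
The function $w=z+B(z,z)$ solves $(\partial_t+i\Lambda)w=g+R+2B(g,z)\in\stz^*$, so $e^{it\Lambda}w(t)$ converges.
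By \eqref{zeq}, $\dot z\in L^\infty l^2+L^2l^2$, and hence $\|z(t)\|_{l^4}$ is uniformly continuous.
Since it belongs to $L^4$, it tends to zero.
Thus $\|B(z,z)\|_{l^2}\le C_\e\|z\|_{l^4}^2\to0$.
\end{proof}

\section{Asymptotic stability}

In this section $d\ge3$, the conditions (A1)--(A3) hold, and $\e$ is small.
We begin with the breathers themselves, following \cite{MA94}.

By (A1), the orbits near the chosen one can be parametrized by their frequency.
We write them as $x(\omega,\omega t)$, where $x(\omega,\theta)$ is smooth, even and $2\pi$-periodic in $\theta$.
Their energy $\mathcal E(\omega)$ satisfies $\mathcal E'(\omega_0)\ne0$.
Let $Y$ be the space of real sequences with norm $\sup_ne^{|n|}|f_n|$.

\begin{lemma}\label{lem:br}
For $(\e,\omega)$ near $(0,\omega_0)$ there is a $Y$-valued function $\phi$, smooth in $(\e,\omega,\theta)$ and even in $\theta\in\T$, such that
\begin{equation}\label{prof}
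\omega^2\partial_\theta^2\phi+V'(\phi)=\e\Delta\phi .
\end{equation}
For $\e=0$ it equals $x(\omega,\theta)$ at $n=0$ and vanishes elsewhere.
If $|\omega-\omega_0|\le\e$, then
\begin{equation}\label{expand}
N'(\phi_n)=\e\beta\,x_1(\theta)\chi_n+O(\e^2e^{-|n|}),\qquad n\ne0,
\end{equation}
where $x_1$ is a smooth function on $\T$ with mean value $\bar x$.
\end{lemma}

\begin{proof}
Regard \eqref{prof} as an equation for a smooth map from even functions in $C^2(\T;Y)$ to even functions in $C(\T;Y)$.
At $\e=0$ and $\omega=\omega_0$, its linearization is diagonal in $n$.
For $n\ne0$ it is $\omega_0^2\partial_\theta^2+1$, which is invertible by (A2).
For $n=0$ it is the Fredholm operator $\omega_0^2\partial_\theta^2+V''(x)$, of index zero.
Differentiating $x(\omega,\omega t)$ in $\omega$ shows that the even solutions of the homogeneous equation on $\R$ are the multiples of $\partial_\omega x+\omega_0^{-1}\theta\,\partial_\theta x$.
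This function is not periodic, so the operator is invertible.

The implicit function theorem gives $\phi$, and \eqref{prof} gives its smoothness in $\theta$.
Differentiating \eqref{prof} in $\e$ at $(0,\omega_0)$, we find $\partial_\e\phi_n=x_1\chi_n$ for $n\ne0$, where $\omega_0^2x_1''+x_1=x(\omega_0,\cdot)$.
Hence $x_1$ has mean $\bar x$, and \eqref{expand} follows from Taylor's formula.
\end{proof}

We set $\Phi(\omega,\theta)=(\phi,\omega\partial_\theta\phi)$, and denote its derivatives by $\Phi_\omega$, $\Phi_\theta$, and so on.
All of them are bounded in $Y\times Y$, and their restrictions to $n\ne0$ are $O(\e)$ in this norm.
Let
\[
\Omega((q,p),(q',p'))=\sum_n(q_np_n'-p_nq_n').
\]
Differentiating $\mathcal E=\frac12\omega^2(\partial_\theta x)^2+V(x)$ in $\omega$ gives
\begin{equation}\label{symp}
\Omega(\Phi_\omega,\Phi_\theta)=-\mathcal E'(\omega)/\omega+O(\e),
\end{equation}
and the same formula holds for the contribution of the site $0$ alone.

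By \eqref{symp} and the implicit function theorem, a solution as in Theorem \ref{thm:stab} can be written as
\begin{equation}\label{decomp}
u(t)=\Phi(\omega(t),\theta(t))+\xi(t),\qquad\Omega(\xi,\Phi_\omega)=\Omega(\xi,\Phi_\theta)=0,
\end{equation}
with $|\omega(0)-\omega_0|+\|\xi(0)\|_{l^2}\le C\delta_0$.
The decomposition is $C^1$ in $t$, and it can be continued as long as $\omega-\omega_0$ and $\xi$ remain small.
We work on an interval $[0,t_1)$, at first finite, on which
\begin{equation}\label{boot}
|\omega(t)-\omega_0|\le\e,\qquad\|\xi\|_{\stz}\le\delta_1 .
\end{equation}
Here $\delta_1\le\e$ will be chosen depending on $\e$.
Write $\xi=(r,s)$ and $\alpha=\dot\theta-\omega$, and let $\xi'$ be the restriction of $\xi$ to $n\ne0$.

\begin{lemma}\label{lem:mod}
Under \eqref{boot} we have
\begin{equation}\label{mod}
|\dot\omega|+|\alpha|\le C\|\xi\|_-^2,\qquad|\xi_0|\le C\e\|\xi'\|_- .
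\end{equation}
Moreover,
\begin{equation}\label{xieq}
\dot r=s+h_1,\qquad\dot s=-\Lambda^2r-N(r)-N'(\phi)r+h_2,
\end{equation}
where $h=(h_1,h_2)$ satisfies $\|h\|_+\le C\|\xi\|_{l^2}\|\xi\|_-$.
\end{lemma}

\begin{proof}
Write \eqref{KG} as $\dot u=X(u)$ and let $L=DX(\Phi)$.
Since $X(\Phi)=\omega\Phi_\theta$,
\begin{equation}\label{full}
\dot\xi=L\xi+Z-\dot\omega\Phi_\omega-\alpha\Phi_\theta,\qquad Z=-\big(0,\ N(\phi+r)-N(\phi)-N'(\phi)r\big),
\end{equation}
and
\[
L\Phi_\theta=\omega\Phi_{\theta\theta},\qquad L\Phi_\omega=\Phi_\theta+\omega\Phi_{\theta\omega}.
\]
We also have $\Omega(L\xi,\cdot)=-\Omega(\xi,L\,\cdot)$.
Differentiating the two constraints in \eqref{decomp}, and using these identities together with $\Omega(\xi,\Phi_\theta)=0$, we obtain
\begin{align*}
\dot\omega\,\Omega(\Phi_\omega,\Phi_\theta)&=\Omega(Z,\Phi_\theta)+\Omega(\xi,\dot\omega\Phi_{\theta\omega}+\alpha\Phi_{\theta\theta}),\\
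\alpha\,\Omega(\Phi_\theta,\Phi_\omega)&=\Omega(Z,\Phi_\omega)+\Omega(\xi,\dot\omega\Phi_{\omega\omega}+\alpha\Phi_{\theta\omega}).
\end{align*}
The terms containing $Z$ are $O(\|\xi\|_-^2)$, because $|Z_n|\le Cr_n^2$.
The last terms are $O(\e)(|\dot\omega|+|\alpha|)$.
With \eqref{symp}, this proves the first bound in \eqref{mod}.

The components of $\Phi_\omega$ and $\Phi_\theta$ at the site $0$ form a basis of $\R^2$, with determinant bounded away from zero.
The other sites contribute $O(\e\|\xi'\|_-)$ to the constraints.
This proves the second bound.

Finally, \eqref{full} is \eqref{xieq} with $h=Z+(0,N(r))-\dot\omega\Phi_\omega-\alpha\Phi_\theta$.
Since $N(0)=N'(0)=0$,
\[
N(\phi+r)-N(\phi)-N'(\phi)r-N(r)=r^2\int_0^1(1-\tau)\big(N''(\phi+\tau r)-N''(\tau r)\big)\,d\tau .
\]
This is $O(e^{-|n|}r_n^2)$, and the bound on $h$ follows.
\end{proof}

Define $\xi^f=(r^f,s^f)$ by
\[
\dot r^f=s^f,\qquad\dot s^f=-\Lambda^2r^f-N(r),\qquad\xi^f(0)=\xi(0).
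\]
The difference $\xi-\xi^f$ is driven by localized terms only.
The next lemma is the main step, and it is here that (A3) and the second part of (A2) are used.

\begin{lemma}\label{lem:key}
If $\e$ is small enough and \eqref{boot} holds, then
\[
\|\xi\|_{L^2l^2_-}\le C\e^{-1}\big(\|\xi^f\|_{L^2l^2_-}+\|\xi\|_{\stz}^2\big).
\]
\end{lemma}

\begin{proof}
Let $\eta=(\eta_1,\eta_2)$ be the restriction of $\xi-\xi^f$ to $n\ne0$.
Then $\eta(0)=0$, and by \eqref{mod},
\begin{equation}\label{slave}
|\xi_0|\le C\e(\|\eta\|_-+\|\xi^f\|_-).
\end{equation}On $n\ne0$ we have $\Delta(r-r^f)=\Delta_D\eta_1+(r_0-r_0^f)\chi$.
Inserting this, \eqref{expand} and \eqref{slave} into \eqref{xieq}, we get
\begin{equation}\label{eta}
\dot\eta=(A_0+\e A_1)\eta+\e\chi M(\theta)\eta+F,
\end{equation}
where
\[
A_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
A_1=\begin{pmatrix}0&0\\-H&0\end{pmatrix},\quad
M(\theta)=\begin{pmatrix}0&0\\\gamma-\beta x_1(\theta)&0\end{pmatrix},
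\]
and
\begin{equation}\label{Fbound}
\|F\|_+\le C\e^2\|\eta\|_-+C\|\xi^f\|_-+\|h\|_+ .
\end{equation}

The term $\e\chi M\eta$ is too large to be absorbed by Lemma \ref{lem:loc}, so we average it out.
There is a smooth real $2\times2$ matrix $S(\theta)$ on $\T$ such that
\begin{equation}\label{hom}
\omega_0S'-[A_0,S]=M .
\end{equation}
Indeed, if $\beta=0$ then $M=0$, and we take $S=0$.
Otherwise, $M$ has mean zero because $\gamma=\beta\bar x$.
The map $S\mapsto[A_0,S]$ has the eigenvalues $0,\pm2i$, and by (A2) these differ from $ik\omega_0$ for all integers $k\ne0$.
So \eqref{hom} can be solved by Fourier series.

Put $\tilde\eta=\eta-\e\chi S(\theta)\eta$.
By \eqref{eta} and \eqref{hom},
\begin{align*}
\dot{\tilde\eta}-(A_0+\e A_1)\tilde\eta={}&\e(\omega_0-\dot\theta)\chi S'\eta+(1-\e\chi S)F\\
&+\e^2\big(A_1\chi S-\chi SA_1-\chi SM\big)\eta .
\end{align*}
By \eqref{boot} and \eqref{mod}, $|\dot\theta-\omega_0|\le C\e$.
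The operator multiplying $\e^2$ involves only finitely many sites.
Hence the right side obeys the bound \eqref{Fbound}, up to a constant factor.
We also have $\tilde\eta(0)=0$, and $\|\eta\|_-\le2\|\tilde\eta\|_-$ for small $\e$.
Lemma \ref{lem:loc} with $\mathsf H=H$ therefore gives
\[
\|\eta\|_{L^2l^2_-}\le C\e\|\eta\|_{L^2l^2_-}+C\e^{-1}\big(\|\xi^f\|_{L^2l^2_-}+\|h\|_{L^2l^2_+}\big).
\]
Since $C$ does not depend on $\e$, the first term can be absorbed.
We conclude by \eqref{slave} and the bound $\|h\|_{L^2l^2_+}\le C\|\xi\|_{\stz}^2$ from Lemma \ref{lem:mod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Fix $\e$ so small that the lemmas above apply.
By \eqref{xieq}, the function $z=\Lambda r+is$ solves \eqref{zeq} with
\[
g=\Lambda h_1+i(h_2-N'(\phi)r),\qquad\|g\|_{L^2l^2_+}\le C_\e\|\xi\|_{L^2l^2_-}.
\]
The norms of $z$ and $\xi$ are equivalent, and $z^f=\Lambda r^f+is^f$.
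For small $\delta_1$, Lemma \ref{lem:free} gives
\[
\|\xi^f\|_{\stz}\le C_\e(\delta_0+\|\xi\|_{\stz}^2).
\]
By Lemma \ref{lem:key}, the same bound holds for $\|\xi\|_{L^2l^2_-}$, and hence for $\|g\|_{L^2l^2_+}$.
Since $(\partial_t+i\Lambda)(z-z^f)=g$ with zero initial data, Lemma \ref{lem:stz} gives it for $\|\xi-\xi^f\|_{\stz}$ as well.
Together with \eqref{mod}, we have shown
\[
\|\xi\|_{\stz}+\sup_{t<t_1}|\omega(t)-\omega_0|\le C_\e(\delta_0+\|\xi\|_{\stz}^2).
\]

Choose $\delta_1$ so that $C_\e\delta_1\le1/2$.
Then the left side is at most $2C_\e\delta_0$.
If $\delta$ is small enough, this improves both inequalities in \eqref{boot}.
By continuity, the solution and the decomposition exist for all $t\ge0$, and the bound holds with $t_1=\infty$.
In particular, $u(t)$ stays within $C_\e\delta_0$ of $\Phi(\omega_0,\T)$.

By \eqref{mod}, $\dot\omega$ is integrable, so $\omega(t)$ has a limit $\omega_+$.
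By Lemma \ref{lem:free}, $\|\xi(t)-U_0(t)u_+\|_{\mathcal H}\to0$ for some $u_+$ with $\|u_+\|_{\mathcal H}\le C_\e\delta_0$, and $\|\xi(t)\|_-\le C\|\xi(t)\|_{l^4}\to0$.
Thus $\alpha\to0$ and $\dot\theta\to\omega_+$.
Since $\Phi(\omega(t),\cdot)\to\Phi(\omega_+,\cdot)$ uniformly on $\T$, the theorem follows from \eqref{decomp}.
\end{proof}

\section{Energy threshold}

Now $\e>0$ is arbitrary and fixed, and $V\ge0$.
We first check that small energy means small norm.

\begin{lemma}\label{lem:en}
There exists $E_1>0$ such that every $u\in\mathcal H$ with $E<E_1$ satisfies $\|u\|_{\mathcal H}^2\le4E$.
\end{lemma}

\begin{proof}
Choose $a>0$ such that $V(q)\ge q^2/4$ for $|q|\le2a$, and let $E_1=\min(a^2/4,\e a^2/2)$.
If $E<E_1$, then no site has $a\le|q_n|\le2a$, and the values at neighboring sites differ by less than $a$.
Since $\Z^d$ is connected and $q_n\to0$ at infinity, $|q_n|<a$ for all $n$.
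The claim follows.
\end{proof}

For a solution of \eqref{KG}, the function $z=\Lambda q+i\dot q$ solves \eqref{zeq} with $g=0$.
If $E<E_1$, the solution is global and
\begin{equation}\label{mass}
m:=\sup_t\|z(t)\|_{l^2}\le C_\e E^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:thr}, part 1]
Here $z^f=z$.
By Lemma \ref{lem:free}, $\|z\|_{\stz}\le C_\e(m+\|z\|_{\stz}^2)$ on every interval where $\|z\|_{\stz}\le1$.
For small $E$, continuity in the length of the interval gives $\|z\|_{\stz}\le2C_\e m$ on $[0,\infty)$.
By the same lemma, the solution scatters and $\|z(t)\|_{l^4}\to0$.
If it is periodic, it must vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thr}, part 2]
Let $d=2$, and let $z\ne0$ have period $T$.
We may assume that $E$, and hence $m$, is small, since otherwise the assertion holds with a smaller $c$.
We take the time norm first, with respect to the measure $dt/T$ on one period, and put
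\[
a=\|z\|_{l^4_nL^2_t},\qquad b=\|z\|_{l^4_nL^\infty_t}.
\]
Then $0<a\le m$.
For each $n$,
\[
\sup_t|z_n|^2\le\|z_n\|_{L^2_t}^2+2T\|z_n\|_{L^2_t}\|\dot z_n\|_{L^2_t},
\]
and $\|\dot z\|_{l^4_nL^2_t}\le C_\e a$ by \eqref{zeq}.
Therefore
\begin{equation}\label{ab}
b\le C_\e(1+T)^{1/2}a .
\end{equation}

Let $w=z+B(z,z)$, so that $(\partial_t+i\Lambda)w=R$ by \eqref{nf}.
Lemma \ref{lem:nf} and H\"older's inequality give
\[
\|B(z,z)\|_{l^4_nL^2_t}\le C_\e ma,\qquad\|w\|_{L^2_tl^2_n}\le C_\e m,\qquad\|R\|_{l^{4/3}_nL^2_t}\le C_\e ab^2 .
\]
In particular $a\le2\|w\|_{l^4_nL^2_t}$ for small $m$.
Expand $w=\sum_jw^{(j)}e^{-i\mu_jt}$ and $R=\sum_jR^{(j)}e^{-i\mu_jt}$, where $\mu_j=2\pi j/T$.
Then $i(\Lambda-\mu_j)w^{(j)}=R^{(j)}$.
We apply Lemma \ref{lem:gn} to every harmonic, with the same $\nu$.
By Parseval's identity and Minkowski's inequality, which applies in both places since $4/3\le2\le4$,
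\begin{align*}
a\le2\Big(\sum_j\|w^{(j)}\|_{l^4}^2\Big)^{1/2}
&\le C_\e\nu^{1/4}\|w\|_{L^2_tl^2_n}+C_\e\nu^{-1/2}\Big(\sum_j\|R^{(j)}\|_{l^{4/3}}^2\Big)^{1/2}\\
&\le C_\e'\nu^{1/4}m+C_\e'\nu^{-1/2}ab^2 .
\end{align*}
Choosing $\nu^{1/2}=2C_\e'b^2$, we obtain $a\le C_\e mb$.
With \eqref{ab} and \eqref{mass}, this gives $1\le C_\e(1+T)m^2\le C_\e(1+T)E$, which is the assertion.
\end{proof}

\end{document}
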